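# Quasi-isometric classification of the groups $F/[N,N]$

Claude

*Autonomous unpublished manuscript*

## Introduction

The quasi-isometric classification of solvable groups is open, and among infinitely presented groups the best understood examples are wreath products. Eskin, Fisher and Whyte [EFW] classified the lamplighter groups over $\mathbf Z$. Genevois and Tessera [GT1] classified those over finitely presented one-ended groups. All of these groups are split extensions.

The classical source of non-split extensions is the following construction. Given a presentation $Q=F_k/N$, where $F_k$ is free of rank $k$, form
$$F_k/[N,N].$$
This is an extension of $Q$ by its relation module. The standard presentation of $\mathbf Z^d$ gives the free metabelian group of rank $d$. We classify these groups up to quasi-isometry when $Q$ has finite asymptotic dimension, for instance when $Q$ is polycyclic or hyperbolic.

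Throughout, $Q$ is infinite and $N\neq 1$, so that $k\ge 2$. We write $[j]$ for a discrete metric space with $j$ points.

**Theorem A (Quasi-isometric classification).** *Let $Q=F_k/N$ and $Q'=F_{k'}/N'$ have finite asymptotic dimension. Then $F_k/[N,N]$ and $F_{k'}/[N',N']$ are quasi-isometric if and only if $Q\times[k-1]$ and $Q'\times[k'-1]$ are bilipschitz equivalent.*

We prove more. Every quasi-isometry between the two groups covers a quasi-isometry $Q\to Q'$, and we determine exactly which maps $Q\to Q'$ arise.

If $Q$ were finite, Schreier's formula would show that $F_k/[N,N]$ is virtually abelian of rank $1+(k-1)|Q|$. Theorem A says that the number $(k-1)|Q|$ survives for infinite $Q$, in the form of a bilipschitz type. The presentation can therefore be irrelevant or decisive.

**Corollary.** *Keep the hypotheses of Theorem A.*

1. *If $Q$ is nonamenable, the two groups are quasi-isometric if and only if $Q$ and $Q'$ are.*
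2. *$F_k/[N,N]$ is quasi-isometric to the free metabelian group of rank $d\ge2$ if and only if $Q$ is virtually $\mathbf Z^d$.*
3. *If $Q=Q'=(\mathbf Z/2)\wr\mathbf Z^2$, the two groups are quasi-isometric if and only if $k=k'$.*

**Comparison with wreath products.** Magnus [Mag] embedded $F_k/[N,N]$ in $\mathbf Z^k\wr Q$, and the embedding is undistorted [Va], [Sa]. The two groups are hard to tell apart. For example, the free metabelian group of rank $d$ has the same return probability as $\mathbf Z\wr\mathbf Z^d$ [SZ]. Nevertheless their geometry differs.

**Theorem B.** *Let $Q=F_k/N$ have finite asymptotic dimension. Then $F_k/[N,N]$ is quasi-isometric to some $\mathbf Z^r\wr H$, with $r\geq 1$ and $H$ an infinite finitely generated group of finite asymptotic dimension, if and only if $Q$ is virtually free.*

In particular, a free metabelian group of rank $d\geq 2$ is not quasi-isometric to any $\mathbf Z^r\wr\mathbf Z^m$.

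The closest earlier work is on wreath products. Dyubina [Dyu] observed that bilipschitz equivalences of the factors give quasi-isometries of wreath products. Bensaid, Genevois and Tessera [BGT] obtained converses for infinite lamp groups, assuming that the base is not coarsely separated by subsets of small growth. Scaling factors of quasi-isometries were developed in [Wh], [Dym], [GT2], and Dumoncel [Du] computes them from the growth degrees of the lamp groups. The methods of [GT1] and [BGT] follow the copies of the base group inside a wreath product. By §5.3 below, $F_k/[N,N]$ has no such copies, even coarsely, unless $Q$ is virtually free. We follow the fibers instead.

### Outline of the paper

**Section 1: The geometric model.** The Cayley graph of $F_k/[N,N]$ is the homology cover of the Cayley graph of $Q$. Its vertices have one integer coordinate, called a lamp, for each edge downstairs.

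**Section 2: Flats and the lamps they move.** The fibers contain flats of every dimension. Using the game of Hex, we show that the image of a large cube in such a flat moves some lamp by a linear amount, and that all such lamps are close together. It follows that fibers are preserved up to a logarithmic error.

**Section 3: Descent to the base.** We remove the logarithm. A fixed finite family of points marks certain lamps in the target, and these marks cannot drift.

*A point to note:* the bounded error is needed for Section 4, where the permitted error is proportional to the boundary of a finite set.

**Section 4: The scaling factor.** We compare first Betti numbers of finite subgraphs to obtain the condition in Theorem A.

**Section 5: Finishing the proofs.** For the converse we build a bounded homotopy equivalence between the two Cayley graphs. We then deduce the Corollary and Theorem B.

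**Section 6: Final comments.** We explain what remains open.

## 1. The geometric model

### 1.1 Conventions

Graphs are connected and of bounded degree. Their edges are oriented, and loops and multiple edges are allowed. Maps and distances refer to vertices. For the purpose of measuring distances, an edge is located at its initial vertex.

A set $A$ of vertices is identified with the subgraph it spans, which may be disconnected. We write $\partial A$ for the set of vertices of $A$ adjacent to a vertex outside $A$.

For a quasi-isometry $\phi$ with coarse inverse $\psi$, we fix an integer $L$ such that both are $L$-Lipschitz and both compositions are within $L$ of the identity. Then $d(\phi y,\phi y')\ge d(y,y')/L-2$.

### 1.2 Marked graphs and their covers

A *marked graph* $X$ is one of the following.

* **Type M.** The Cayley graph of $Q=F_k/N$, with $k$ edges leaving each vertex. Every edge is marked.
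* **Type W.** A Cayley graph of an infinite group $H$, with $r\geq1$ loops added at every vertex. Only these loops are marked.

In both cases a group acts transitively on the vertices and preserves the marking.

For a walk $\gamma$ in $X$, let $\langle\gamma\rangle$ be the vector of signed numbers of times that $\gamma$ crosses each marked edge. Fix a base vertex. The graph $\widetilde X$ has as vertices the pairs
$$y=(\pi y,u(y))=(x,\langle\gamma\rangle),$$
where $\gamma$ is a walk from the base vertex to $x$. Its edges come from extending walks by one step. The map $\pi\colon\widetilde X\to X$ is a covering. We call a marked edge $e$, together with its coordinate $u_e$, a *lamp*.

In type M, $\widetilde X$ is the maximal abelian cover of $X$, and so it is the Cayley graph of $F_k/[N,N]$; see [DLS]. In type W it is a Cayley graph of $\mathbf Z^r\wr H$.

The deck group is the abelian group
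$$M=\{\langle\gamma\rangle:\gamma\text{ closed}\}.$$
It acts by $u(my)=m+u(y)$, and it is transitive on each fiber of $\pi$.

**Lemma 1.1.** *Let $X$ be a marked graph.*

1. *We have $\|u(y)-u(y')\|_1\le d(y,y')$. If $u_e(y)\ne u_e(y')$, then the projection of every path from $y$ to $y'$ crosses $e$. In particular $d(\pi y,e)\le d(y,y')$.*
2. *For each $D$ there is $C_D\geq1$ with the following property. If $y$ and $y'$ are joined by a path that projects into the ball $B(\pi y,D)$, then*
$$d(y,y')\le C_D\big(1+\|u(y)-u(y')\|_\infty\big).$$
3. *For each $j$ there is $\lambda_j$ with the following property. Every vertex $x$ is the base of $j$ closed walks of length at most $\lambda_j$ whose vectors $m_1,\dots,m_j\in M$ are nonzero and have disjoint supports.*

*Proof.* Part (1) holds because a step in $\widetilde X$ changes only the coordinate of the edge it covers, and changes it by one.

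For (2), choose a geodesic spanning tree of the ball, rooted at $\pi y$. For each marked edge $e$ of the ball outside the tree, traverse its fundamental cycle $u_e(y')-u_e(y)$ times. Then follow the tree to $\pi y'$.

This walk has vector $u(y')-u(y)$. In type W this is immediate. In type M it holds because a 1-chain in the ball is determined by its boundary and its coefficients outside the tree. The walk therefore lifts to a path from $y$ to $y'$. Since the ball has boundedly many edges, the bound follows.

For (3), note that $X$ contains an embedded cycle of marked edges, possibly a loop. In type M this is the assumption $N\ne1$. As the group is infinite, the cycle has $j$ disjoint translates. Walk from $x$ to one of them, go around it, and return the same way. Transitivity makes the bound independent of $x$. ∎

## 2. Flats and the lamps they move

In this section and the next, $X$ and $Y$ are marked graphs of finite asymptotic dimension, of either type. We fix a quasi-isometry $\phi\colon\widetilde X\to\widetilde Y$ and put
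$$p=\pi\circ\phi\colon\widetilde X\to Y.$$
Constants may depend on $X$, $Y$ and $L$, but not on the points under discussion.

### 2.1 Colorings

Let $n=1+\operatorname{asdim}Y$. For $y\in\widetilde X$, take $m_1,\dots,m_{2n}$ as in Lemma 1.1(3) at the vertex $\pi y$. We use the same choice for all points of one fiber. Define
$$g=g_y\colon\mathbf Z^{2n}\to\widetilde Y,\qquad g(a)=\phi\Big(\big(\textstyle\sum a_im_i\big)y\Big).$$
With $\Lambda=2nL\lambda_{2n}$ we have
$$\|a-a'\|_\infty/L-2\ \le\ d(g(a),g(a'))\ \le\ \Lambda\|a-a'\|_\infty. \tag{2.1}$$

By the definition of asymptotic dimension, we can color the vertices of $Y$ with colors $1,\dots,n$ so that, for some $D_0$, the following holds. Every sequence of vertices of one color, with consecutive terms at distance at most $\Lambda$, has diameter at most $D_0$.

A *chain* in a lattice is a sequence whose consecutive terms have $\ell^\infty$-distance at most 1. We use the following theorem, which is a standard tool for bounding dimension from below.

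**Hex theorem** [Ga]. *Color the points of $\{0,\dots,T\}^j$ with $j$ colors, one assigned to each coordinate. Then there is a monochromatic chain joining the two opposite faces that belong to the coordinate of its color.*

Say that a lamp $e$ of $Y$ *moves by $t$ on* a set $A\subset\mathbf Z^{2n}$ if $u_e\circ g$ takes two values on $A$ that differ by at least $t$.

**Lemma 2.1.** *There are constants $c_0\in(0,1]$, $t_0$ and $D_1$ with the following property. Let $a_0,\dots,a_j$ be a chain such that the vertices $\pi g(a_i)$ all have one color, and suppose that $\|a_j-a_0\|_\infty\ge t\ge t_0$. Then some lamp within distance $D_1$ of $\pi g(a_0)$ moves by $c_0t$ on $\{a_0,a_j\}$.*

*Proof.* Join consecutive points $g(a_i)$ by geodesics. The resulting path projects into the ball of radius $D_1=D_0+\Lambda$ about $\pi g(a_0)$. By (2.1) and Lemma 1.1(2),
$$t/L-2\le C_{D_1}\big(1+\|u(g(a_j))-u(g(a_0))\|_\infty\big).$$
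Take $c_0=1/(2LC_{D_1})$ and $t_0=2L(C_{D_1}+2)$. By Lemma 1.1(1), any lamp that changes lies in the ball. ∎

Let
$$K_T=\{0,\dots,T\}^n\times\{0\}^n\subset\mathbf Z^{2n}.$$
Color each $a\in K_T$ with the color of $\pi g(a)$. The Hex theorem and Lemma 2.1 give:

**Corollary 2.2.** *For $T\ge t_0$, some lamp moves by $c_0T$ on $K_T$.* ∎

### 2.2 The moving lamps are close together

**Lemma 2.3.** *For each $\eta>0$, the number of lamps that move by $\eta T$ on $P=\{0,\dots,T\}^{2n}$ is bounded independently of $T\geq1$ and of $y$.*

*Proof.* Choose a grid $P_0\subset P$ containing $0$, with at most $(1+4\Lambda/\eta)^{2n}$ points, such that every point of $P$ is within $\eta T/(4\Lambda)$ of $P_0$.

A lamp that moves by $\eta T$ on $P$ moves by $\eta T/2$ on $P_0$. Hence it moves by $\eta T/4$ on $\{0,a\}$ for some $a\in P_0$. Since
$$\|u(g(a))-u(g(0))\|_1\le\Lambda T,$$
each $a$ accounts for at most $4\Lambda/\eta$ lamps. ∎

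The next lemma uses the $n$ coordinates that $K_T$ leaves free.

**Lemma 2.4.** *For each $\varepsilon\in(0,1]$ there are $T_0$ and $D$ such that, for $T\geq T_0$, any two lamps that move by $\varepsilon T$ on $K_T$ are at distance at most $D$.*

*Proof.* Let $e$ and $e'$ be two such lamps, and put $\ell=d(e,e')$. The movement of each lamp is witnessed by two points of $K_T$. Choose a chain $\gamma(0),\dots,\gamma(3T)$ in $\{0,\dots,T\}^n$ through all four witnesses.

Put $W=\lfloor\varepsilon T/(3\Lambda)\rfloor$. Take $T_0$ so large that $W\ge t_0$ and $W\geq\varepsilon T/(6\Lambda)$. Define
$$G\colon\{0,\dots,3T\}^{n+1}\to P,\qquad G(s,b_1,\dots,b_n)=\Big(\gamma(s),\Big\lfloor\frac{Wb_1}{3T}\Big\rfloor,\dots,\Big\lfloor\frac{Wb_n}{3T}\Big\rfloor\Big).$$
This map takes chains to chains. Let $\rho(z)=d(\pi g(G(z)),e)$. It changes by at most $\Lambda$ along each step of a chain.

*Step 1: the level sets of $\rho$ separate.* Consider a chain from the face $s=0$ to the face $s=3T$. It meets the two slices corresponding to the witnesses for $e$. On each of these slices, $u_e\circ g\circ G$ is within $\Lambda W\le\varepsilon T/3$ of its value at the witness. So $u_e$ changes somewhere along the chain, and by Lemma 1.1(1) we have $\rho\le\Lambda$ there.

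The same argument for $e'$ gives a point of the chain with $\rho\ge\ell-\Lambda$. Therefore, for every integer $0\le j\le\ell-\Lambda$, the chain meets
$$S_j=\{z: j\le\rho(z)\le j+\Lambda\}.$$

*Step 2: each level set produces a moving lamp.* Fix such a $j$. Give the points outside $S_j$ the color $0$, assigned to the coordinate $s$. Give a point $z\in S_j$ the color $i$ of $\pi g(G(z))$, assigned to the coordinate $b_i$.

By Step 1, no chain of color $0$ joins its two faces. So the Hex theorem gives a monochromatic chain in $S_j$ from $b_i=0$ to $b_i=3T$, for some $i$. The images of its endpoints under $G$ are at distance at least $W$. Lemma 2.1 now gives a lamp $e_j$ that moves by $c_0W$ on $P$ and satisfies
$$|d(e_j,e)-j|\le\Lambda+D_1.$$

*Step 3: counting.* At least $(\ell-\Lambda)/(2\Lambda+2D_1+1)$ of the lamps $e_j$ are distinct. Lemma 2.3, with $\eta=c_0\varepsilon/(6\Lambda)$, therefore bounds $\ell$. ∎

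### 2.3 A logarithmic estimate

**Proposition 2.5.** *There is a constant $C$ such that, whenever $\pi y=\pi y'$,*
$$d(py,py')\le C\log\big(2+d(y,y')\big).$$

*Proof.* Take $T_0$ and $D$ from Lemma 2.4 for $\varepsilon=c_0/2$. Fix an integer $T_*\ge\max(t_0,T_0)$. For each $i\geq 0$, use Corollary 2.2 to choose a lamp $e_i(y)$ that moves by $c_02^iT_*$ on $K_{2^iT_*}$, with respect to $g_y$.

By Lemma 1.1(1), $d(py,e_0(y))\le\Lambda T_*$. Applying Lemma 2.4 on $K_{2^{i+1}T_*}$ gives $d(e_i(y),e_{i+1}(y))\le D$. Hence
$$d(py,e_i(y))\le\Lambda T_*+iD, \tag{2.2}$$
and the same holds for $y'$.

Deck transformations are isometries, so $d(g_y(a),g_{y'}(a))\le L\,d(y,y')$ for all $a$. Let $i$ be the least index with $c_02^iT_*\ge4L\,d(y,y')$. Then $e_i(y)$ moves by $\varepsilon2^iT_*$ on $K_{2^iT_*}$ with respect to $g_{y'}$ as well. Lemma 2.4 gives $d(e_i(y),e_i(y'))\le D$. Combine this with (2.2). ∎

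For arbitrary $y$ and $y'$, we can move $y'$ into the fiber of $y$ by lifting a geodesic of $X$. This gives
$$d(py,py')\le L\,d(\pi y,\pi y')+C\log\big(2+2d(y,y')\big).$$
Apply this inequality to the coarse inverse $\psi$, at the points $\phi y$ and $\phi y'$. We obtain a constant $C_1$ such that
$$d(\pi y,\pi y')\le L\,d(py,py')+C_1\log\big(2+d(y,y')\big). \tag{2.3}$$

## 3. Descent to the base

The goal of this section is the following.

**Theorem 3.1.** *There is a quasi-isometry $f\colon X\to Y$ such that $\pi\circ\phi$ is at bounded distance from $f\circ\pi$.*

We then say that $\phi$ *covers* $f$.

### 3.1 Straight paths

Call a path $y_0,\dots,y_\ell$ in $\widetilde X$ *straight* if it projects to a geodesic of $X$. Then $d(\pi y_i,\pi y_j)=d(y_i,y_j)=|i-j|$. So (2.3) gives a constant $C_2$ with
$$d(py_i,py_j)\ge\frac{|i-j|}{2L}-C_2. \tag{3.1}$$

Fix a lamp $e$ of $Y$. The step from $y_i$ to $y_{i+1}$ changes $u_e\circ\phi$ by at most $L$, and it changes it only if $d(py_i,e)\le L$. By (3.1), boundedly many indices $i$ satisfy this condition. So there is a constant $V$ such that
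$$|u_e(\phi y_0)-u_e(\phi y_\ell)|\le V \tag{3.2}$$
for every straight path and every lamp.

### 3.2 Marks that cannot drift

Fix once and for all an integer $T\ge t_0$ with $c_0T>4V$, and an integer
$$\ell_0\ge2L(L+C_2+2\Lambda T).$$

**Lemma 3.2.** *Let $x_0,x\in X$. Suppose that $y$ and $y'$ lie over $x$ and are joined by a path whose projection avoids $B(x_0,\ell_0)$. Then*
$$d(py,py')\le2L\,d(x,x_0)+2\Lambda T.$$

*Proof.* Use the vectors $m_i$ chosen at $x_0$, and put
$$\mathcal K=\Big\{\sum a_im_i:a\in K_T\Big\}\subset M.$$
For any $z\in\widetilde X$, let $\Sigma(z)$ be the set of lamps $e$ for which the function $m\mapsto u_e(\phi(mz))$ has oscillation greater than $2V$ on $\mathcal K$.

Let $\hat z$ be the endpoint of a straight path from $z$ to the fiber over $x_0$. The translate of this path by $m$ is straight and joins $mz$ to $m\hat z$. By (3.2), the oscillations of any lamp at $z$ and at $\hat z$ differ by at most $2V$. This has two consequences.

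* The set $\Sigma(z)$ is nonempty, by Corollary 2.2 and the choice of $T$.
* Every $e\in\Sigma(z)$ has nonzero oscillation at $\hat z$. Hence $d(p\hat z,e)\le\Lambda T$.

We also have $d(p(m\hat z),p\hat z)\le\Lambda T$ for $m\in\mathcal K$. So for $e\in\Sigma(z)$ and $m\in\mathcal K$, the Lipschitz bound and (3.1) give
$$d(pz,e)\le L\,d(\pi z,x_0)+\Lambda T, \tag{3.3}$$
$$d(p(mz),e)\ge\frac{d(\pi z,x_0)}{2L}-C_2-2\Lambda T. \tag{3.4}$$

Suppose that $z$ and $z'$ are adjacent and that both project outside $B(x_0,\ell_0)$. For $e\in\Sigma(z)$, the right side of (3.4) exceeds $L$. By Lemma 1.1(1),
$$u_e(\phi(mz))=u_e(\phi(mz'))\quad\text{for all } m\in\mathcal K.$$
Thus $\Sigma(z)\subset\Sigma(z')$, and by symmetry the two sets are equal.

It follows that $\Sigma(y)=\Sigma(y')$. Choose a lamp in this set and apply (3.3) to both $y$ and $y'$. ∎

### 3.3 Proof of Theorem 3.1

Fix $x_0\in X$, and put $B=B(x_0,\ell_0)$. Let $U_1,\dots,U_s$ be the components of $X\setminus B$. Choose $R>\ell_0$ so that, for each $i$, the vertices of $U_i$ adjacent to $B$ all lie in one component of $U_i\cap B(x_0,R)$. By transitivity, $s$ and $R$ can be taken independent of $x_0$.

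For a connected subgraph $U$, let $M(U)\subset M$ be the subgroup of vectors of closed walks in $U$. We claim that
$$M=M(B(x_0,R))+M(U_1)+\dots+M(U_s). \tag{3.5}$$
Indeed, take a closed walk based at $x_0$. Replace each maximal subwalk in $U_i$ by a walk in $U_i\cap B(x_0,R)$ with the same endpoints. Each replacement changes the vector by an element of $M(U_i)$, and the final walk lies in $B(x_0,R)$.

We now bound $d(p(my),py)$, for all $y$ over $x_0$, when $m$ lies in one of the summands.

* Suppose $m\in M(U_i)$. Lift a path of length $\ell_0+1$ from $x_0$ to $U_i$, starting at $y$, and call its endpoint $y_1$. The points $y_1$ and $my_1$ are joined by a path over $U_i$. Lemma 3.2 gives
$$d(p(my),py)\le4L(\ell_0+1)+2\Lambda T.$$
* Suppose $m\in M(B(x_0,R))$. Choose $x_1$ with $d(x_0,x_1)=R+\ell_0+1$. The points $y$ and $my$ are joined by a path whose projection avoids $B(x_1,\ell_0)$. Lemma 3.2 gives
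$$d(p(my),py)\le2L(R+\ell_0+1)+2\Lambda T.$$

By (3.5), every $m\in M$ is a sum of $s+1$ such elements. Hence the images under $p$ of the fibers of $\pi$ have uniformly bounded diameter.

Define $f(x)=py$ for any choice of $y$ over $x$. This map is Lipschitz, because adjacent vertices have adjacent lifts. The same construction applied to $\psi$ gives a Lipschitz map $\bar f\colon Y\to X$. Since $\phi$ and $\psi$ are coarse inverses, so are $f$ and $\bar f$. ∎

## 4. The scaling factor

From now until §5.3, $X$ and $Y$ are the type M graphs of $Q=F_k/N$ and $Q'=F_{k'}/N'$.

### 4.1 Weights

For bounded functions $a,b\colon Y\to\mathbf Z$, write $a\sim b$ if there is a constant $C$ such that
$$\Big|\sum_{z\in B}\big(a(z)-b(z)\big)\Big|\le C|\partial B|\qquad\text{for all finite }B\subset Y.$$
This is equality in the uniformly finite homology of Block and Weinberger [BW]; see [Wh]. If $Q'$ is nonamenable, all bounded functions are equivalent.

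A *weight* is a bounded nonnegative integer function. We picture it as a collection of tokens placed on the vertices. It is *dense* if every vertex is within a uniformly bounded distance of a token. Moving tokens by bounded distances does not change the class of a weight. We need the converse.

**Whyte's theorem** [Wh]. *If $a$ and $b$ are dense weights and $a\sim b$, then there is a bijection between their tokens with bounded displacement.*

For a quasi-isometry $f\colon X\to Y$, put $(f_*1)(z)=|f^{-1}(z)|$. Call $f$ *balanced* if
$$(k-1)f_*1\sim(k'-1)1.$$
In the language of [GT2], $f$ is quasi-$\kappa$-to-one with $\kappa=(k'-1)/(k-1)$.

The tokens of these two weights are $Q\times[k-1]$ and $Q'\times[k'-1]$. A bijective quasi-isometry between uniformly discrete spaces is bilipschitz. So Whyte's theorem gives:

**Lemma 4.1.** *A balanced quasi-isometry $X\to Y$ exists if and only if $Q\times[k-1]$ and $Q'\times[k'-1]$ are bilipschitz equivalent.* ∎

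### 4.2 Counting cycles

**Proposition 4.2.** *If a quasi-isometry $\phi\colon\widetilde X\to\widetilde Y$ covers a quasi-isometry $f\colon X\to Y$, then $f$ is balanced.*

*Proof.* Let $C_3$ bound the distance between $\pi\phi$ and $f\pi$, and put $r=L+2C_3$. Then $f$ is $r$-Lipschitz. For a finite connected $A\subset X$, let $A^+$ be the $r$-neighborhood of $f(A)$. It is connected.

A component $\widetilde A$ of $\pi^{-1}(A)$ is the maximal abelian cover of $A$, because $H_1(A)\to H_1(X)$ is injective. It therefore has polynomial growth of degree $b_1(A)$, and similarly for $A^+$.

The map $\phi$ sends $\widetilde A$ into one component of $\pi^{-1}(A^+)$. It is $L$-Lipschitz for the path metrics of these two components, and its point preimages have bounded size. Comparing growth gives $b_1(A)\le b_1(A^+)$.

Every vertex of $X$ has $k$ outgoing edges, and every vertex of $Y$ has $k'$. Computing Euler characteristics gives
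$$(k-1)|A|-k|\partial A|\le b_1(A)\le b_1(A^+)\le(k'-1)|A^+|+1. \tag{4.1}$$

Now let $B\subset Y$ be finite. Put $A=f^{-1}(B)$, and let $A_1,\dots,A_s$ be its components. Each component meets $\partial A$. Also, $f(\partial A)$ lies within distance $r$ of $\partial B$. Therefore
$$s\le|\partial A|=O(|\partial B|).$$

Each vertex $z\in Y$ belongs to boundedly many of the sets $A_i^+$. If $z$ belongs to one of them and $z\notin B$, then $z$ is within $r$ of $\partial B$.

Suppose that $z$ belongs to two of them. Then the corresponding components of $A$ are joined by a path of bounded length whose image under $f$ stays near $z$. This path must leave $A$. So again $z$ is within a bounded distance of $\partial B$. It follows that
$$\sum_i|A_i^+|\le|B|+O(|\partial B|).$$
Summing (4.1) over the components, we get
$$(k-1)|f^{-1}(B)|\le(k'-1)|B|+O(|\partial B|).$$

Finally, apply this inequality to the coarse inverse $\bar f$, which is covered by $\psi$, and to the set $A$. The sets $\bar f^{-1}(A)=(f\bar f)^{-1}(B)$ and $B$ differ only within a bounded distance of $\partial B$. Hence
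$$(k'-1)|B|\le(k-1)|f^{-1}(B)|+O(|\partial B|).$$
The two inequalities say that $f$ is balanced. ∎

## 5. Finishing the proofs

### 5.1 Lifting a balanced quasi-isometry

The following result needs no assumption on asymptotic dimension.

**Proposition 5.1.** *Every balanced quasi-isometry $f\colon X\to Y$ is covered by a quasi-isometry $\widetilde X\to\widetilde Y$.*

A *graph over $Y$* is a graph $Z$ with a quasi-isometry to $Y$, which we call the position map. We regard $X$ as a graph over $Y$ by means of $f$. We write $\widetilde Z$ for the maximal abelian cover of $Z$. We use two moves on graphs over $Y$.

* **Collapse.** Collapse disjoint subtrees of uniformly bounded size. Each new vertex takes the position of one of its preimages.
* **Slide.** Let $Z_0\subset Z$ be a connected subgraph containing all the vertices. Suppose that the endpoints of every remaining edge are at uniformly bounded distance in $Z_0$. Reattach these remaining edges, moving their endpoints by uniformly bounded distances.

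Each move induces a quasi-isometry of maximal abelian covers that changes positions by a bounded amount. For a collapse, the induced map of covers collapses the lifts of the trees.

For a slide, suppose that $e$ is reattached as $e'$. Choose short paths $\alpha,\beta$ in $Z_0$ joining the corresponding endpoints. The substitutions
$$e\mapsto\alpha e'\beta,\qquad e'\mapsto\alpha^{-1}e\beta^{-1}$$
define inverse isomorphisms of the fundamental groupoids. They induce inverse Lipschitz bijections between the vertex sets of the covers.

Write $Z\simeq Z'$ if the two graphs are related by finitely many moves and their inverses. Let $\mathrm e(Z)$ be the function on $Y$ that counts edges minus vertices at each position. The moves preserve its class under $\sim$.

For a weight $a$ on $Y$, let $Z\vee a$ be $Z$ with one loop for each token, attached at a vertex whose position is uniformly close to that token. Up to slides, this graph depends neither on the choices nor on bounded displacements of the tokens.

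*Proof of Proposition 5.1.* We show that $X\simeq Y$.

*Step 1: a supply of loops.* Choose two disjoint embedded cycles in $X$, and take a maximal family of disjoint translates of their union. Remove one edge from every cycle in this family, and call the resulting graph $X_0$. A removed edge can be slid along the rest of its cycle to become a loop. Thus
$$X\simeq X_0\vee(a_1+a_2),$$
where $a_1$ and $a_2$ come from the translates of the first and second cycle. Both weights are dense, by maximality. In the same way, $Y\simeq Y_0\vee(a_1'+a_2')$ with $a_1'$ and $a_2'$ dense.

*Step 2: a common graph.* Let $X_1$ and $Y_1$ be any two graphs over $Y$. Join each vertex of $X_1$ to a nearby vertex of $Y_1$ by a new edge. Also join each vertex of $Y_1$ to a nearby vertex of $X_1$ by a new edge. Call the result $Z$.

Collapse the new edges of the second kind, which form disjoint stars of bounded size. Then slide all edges outside $X_1$ into loops. This gives the first of the equivalences
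$$Z\simeq X_1\vee b,\qquad Z\simeq Y_1\vee b', \tag{5.1}$$
and the second is symmetric. The tokens of $b$ correspond to the vertices of $X_1$ and the edges of $Y_1$. The tokens of $b'$ correspond to the vertices of $Y_1$ and the edges of $X_1$.

*Step 3: there are a graph $Z$ and dense weights $c,c'$ with $X\simeq Z\vee c$ and $Y\simeq Z\vee c'$.*

Suppose first that the groups are nonamenable. Take $X_1=X_0$ and $Y_1=Y_0$. By Whyte's theorem, the tokens of $a_1+a_2$ can be matched, with bounded displacement, to those of $b+a_1+a_2$. So (5.1) gives $X\simeq Z\vee(a_1+a_2)$. The same argument applies to $Y$.

Now suppose that the groups are amenable. By the tiling theorem of Downarowicz, Huczek and Zhang [DHZ], for each $\delta>0$ we can partition $Q$ into tiles $P$ of uniformly bounded diameter with $|\partial P|\le\delta|P|$.

Collapse a spanning tree of each component of each tile in $X_0$, and set aside the resulting loops. This gives
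$$X_0\simeq X_1\vee a_3,$$
where the vertices of $X_1$ are the components of tiles and its edges are the edges of $X_0$ between different tiles. Every component of $P$ meets $\partial P$. So the vertices of $X_1$ in $P$, together with the edges of $X_1$ starting in $P$, number at most $(k+1)\delta|P|$.

Let $w$ be one of the dense weights $a_1,a_1'$, transferred to $X$ by $\bar f$. These weights were fixed before $\delta$. Choose $R$ so that every $R$-ball in $X$ contains a token of $w$, and let $v$ be the size of an $R$-ball.

At least $|P|-v|\partial P|$ vertices of $P$ have their $R$-ball inside $P$. So $P$ contains at least $(1-v\delta)|P|/v$ tokens. For small $\delta$ this exceeds $(k+1)\delta|P|$.

We can therefore assign distinct tokens of $w$ to the vertices and edges of $X_1$, tile by tile, and leave a token unused in every tile. The assignment has bounded displacement, and the unused tokens form a dense weight.

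Construct $Y_1$ in the same way, using $a_2$ and $a_2'$. Up to bounded displacement, we then have $a_1+a_2+a_3=b+c$ with $c$ dense. By (5.1),
$$X\simeq X_1\vee(b+c)\simeq Z\vee c.$$
Likewise $Y\simeq Z\vee c'$ with $c'$ dense.

*Step 4: matching the remaining loops.* Since $f$ is balanced,
$$\mathrm e(Z)+c\ \sim\ \mathrm e(X)=(k-1)f_*1\ \sim\ (k'-1)1=\mathrm e(Y)\ \sim\ \mathrm e(Z)+c'.$$
Thus $c\sim c'$. Whyte's theorem gives $Z\vee c\simeq Z\vee c'$, and so $X\simeq Y$. The induced quasi-isometry of covers changes positions by a bounded amount, which means that it covers $f$. ∎

### 5.2 Proof of Theorem A and the Corollary

By Theorem 3.1, every quasi-isometry $\widetilde X\to\widetilde Y$ covers a quasi-isometry $X\to Y$. By Propositions 4.2 and 5.1, the maps that arise in this way are exactly the balanced ones. Lemma 4.1 now gives Theorem A. ∎

For part (1) of the Corollary, every quasi-isometry between nonamenable groups is balanced.

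For part (2), recall that a group quasi-isometric to $\mathbf Z^d$ is virtually $\mathbf Z^d$ [DK]. Conversely, if $Q$ is virtually $\mathbf Z^d$, then $Q\times[k-1]$ is bilipschitz equivalent to some $\mathbf Z^d\times[j]$. Every such product is bilipschitz equivalent to $\mathbf Z^d$.

For part (3), the group $Q=(\mathbf Z/2)\wr\mathbf Z^2$ is amenable. It has finite asymptotic dimension because it is an extension of $\mathbf Z^2$ by a locally finite group [DS].

Every self quasi-isometry $f$ of $Q$ is at bounded distance from a bijection [GT1], [GT2], so $f_*1\sim1$. If $f$ is balanced, then $(k-k')1\sim0$. Testing on Følner sets gives $k=k'$. Conversely, if $k=k'$ then the identity is balanced. ∎

### 5.3 Proof of Theorem B

Suppose that $Q$ is virtually free of rank $j\ge1$. Present $F_j$ on $j+1$ generators by killing the last one. The associated group $F_{j+1}/[N',N']$ is $\mathbf Z\wr F_j$.

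If $j\ge2$, part (1) of the Corollary shows that $F_k/[N,N]$ is quasi-isometric to it. If $j=1$, then $Q\times[k-1]$ is bilipschitz equivalent to $\mathbf Z$, and Theorem A gives the same conclusion.

Conversely, let $X$ be the type M graph of $Q$, and suppose that $\widetilde X$ is quasi-isometric to $\widetilde Y$, where $Y$ has type W and finite asymptotic dimension. The covering $\widetilde Y\to Y$ has the Lipschitz section $z\mapsto(z,0)$.

By Theorem 3.1, we can transport this section to a Lipschitz map $X\to\widetilde X$ whose composition with $\pi$ is close to the identity. Adjusting it along short paths gives a section $\sigma\colon X\to\widetilde X$ that is $D$-Lipschitz for some $D$. We show that such a section forces $Q$ to be virtually free.

For $x\neq x'$, the 1-chain
$$c=u(\sigma x')-u(\sigma x)$$
has boundary $x'-x$. Its support therefore contains a path $\gamma$ from $x$ to $x'$.

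Given any path from $x$ to $x'$, we can write $c$ as the sum of the corresponding differences over its edges. Each of these is supported within distance $D$ of the path. So $\gamma$ lies within $D$ of *every* path from $x$ to $x'$.

Apply this first to a geodesic from $x$ to $x'$, with midpoint $z$. Nearest points on the geodesic to consecutive vertices of $\gamma$ are at most $2D+1$ apart. Hence $\gamma$ passes within $3D+1$ of $z$. It follows that every path from $x$ to $x'$ passes within $4D+1$ of $z$.

Manning's bottleneck criterion [Man, Theorem 4.6] says that a geodesic space with this property is quasi-isometric to a tree. A finitely generated group quasi-isometric to a tree is virtually free [DK]. ∎

## 6. Final comments

Taking $X=Y$ in §5.2 identifies the image of the natural map
$$\operatorname{QI}(F_k/[N,N])\to\operatorname{QI}(Q).$$
When $Q$ has finite asymptotic dimension, the image consists exactly of the classes represented by bijections of $Q$.

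The hypothesis of finite asymptotic dimension enters only through the coloring in §2.1. Without it, Proposition 5.1 still shows that the condition in Theorem A is sufficient, but our argument does not prove that it is necessary. In particular, we do not treat free solvable groups of derived length at least three. Their quotients $Q$ contain free abelian groups of every rank, and the Hex argument cannot then prevent a flat from being carried into the base.
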